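# Cyclotomic spectra are stable categories up to THH-equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Take the stable ∞-categories whose topological Hochschild homology is bounded below, and invert the THH-equivalences. We prove that the result is exactly the ∞-category of bounded below cyclotomic spectra. Thus the cyclotomic structure is all the structure that THH carries, every bounded below cyclotomic spectrum is the THH of a ring spectrum, and TC is the universal THH-invariant approximation to K-theory. We deduce that the space Ω^∞TC is functorial in polynomial functors. For schemes, the cyclotomic trace becomes a map of λ-rings, and the resulting Adams operations lift those on THH.

## 1. Introduction

Glasman [Gl] constructed a Hodge filtration on THH of commutative rings whose layers are eigenspectra of the Adams operations. His aim was to carry this structure to TC and compare it with K-theory, "ideally by showing that the trace is a map of spectral λ-rings".

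The λ-operations on K-theory come from applying non-additive functors to objects of a category. The difficulty for TC is that its classes are not represented by objects. We show that they are, after an enlargement of the category that THH does not see. This follows from a description of the whole theory of bounded below cyclotomic spectra in terms of categories.

### Results

Let $\mathrm{Cat}$ be the ∞-category of small idempotent-complete stable ∞-categories and exact functors. Let $W$ be the class of exact functors inducing an equivalence on the spectrum THH. Let $\mathrm{Cat}^+$ be the full subcategory of those $C$ with $\mathrm{THH}(C)$ bounded below. It contains the perfect complexes over any connective ring spectrum or quasi-compact quasi-separated (qcqs) scheme.

Write $\mathrm{CycSp}^+\subset \mathrm{CycSp}$ for the bounded below cyclotomic spectra, $\mathcal M$ for the category of localizing motives, and $\iota C$ for the space of objects of $C$. Everything is integral.

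**Theorem A.**

1. The functor $\mathrm{THH}:\mathrm{Cat}^+[W^{-1}]\to \mathrm{CycSp}^+$ is an equivalence of ∞-categories.
2. Let $G$ be the right adjoint of the functor $H:\mathcal M\to\mathrm{CycSp}$ induced by THH. The counit $HGX\to X$ is an equivalence for all bounded below $X$. In particular, $G$ embeds $\mathrm{CycSp}^+$ fully faithfully in $\mathcal M$.

The definition of the source in (1) involves neither circle actions nor Frobenius maps. The boundedness hypothesis cannot be dropped (Proposition 4.2).

**Corollary B.**

1. Every functor on $\mathrm{Cat}^+$ that inverts $W$ factors uniquely through $\mathrm{CycSp}^+$. This applies to any lift of THH along a conservative functor $\mathcal E\to \mathrm{Sp}$.
2. Every bounded below cyclotomic spectrum is $\mathrm{THH}(A)$ for some $\mathbb E_1$-ring $A$.
3. On $\mathrm{Cat}^+$, each of the maps $K\to\mathrm{TC}$, $\Omega^\infty K\to\Omega^\infty\mathrm{TC}$ and $\iota\to\Omega^\infty\mathrm{TC}$ is the initial map from its source to a functor inverting $W$. Explicitly,
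$$\mathrm{TC}(C)\simeq\operatorname{colim}K(C'),\qquad \Omega^\infty\mathrm{TC}(C)\simeq\operatorname{colim}\iota C',$$
where the colimits run over the fully faithful THH-equivalences $C\to C'$.
4. Every $C\in\mathrm{Cat}^+$ admits such an embedding for which the trace $K(C')\to\mathrm{TC}(C')\simeq\mathrm{TC}(C)$ is an equivalence.

A functor is *polynomial* if it is $d$-excisive for some $d$. Let $\mathcal P$ be the ∞-category with the same objects as $\mathrm{Cat}^+$ and with polynomial functors as morphisms.

**Theorem C.** The functor $\Omega^\infty\mathrm{TC}$, together with its map from $\iota$, extends uniquely to $\mathcal P$. The extension preserves finite products. The cyclotomic trace extends to a natural transformation on $\mathcal P$, where $\Omega^\infty K$ has the polynomial functoriality of [BGMN]. The functor $\Omega^\infty\mathrm{TR}$ extends to the polynomial functors that preserve zero objects.

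So any coherent algebraic structure on a category that is given by polynomial functors passes to $\Omega^\infty\mathrm{TC}$, and the trace preserves it. In particular:

**Theorem D.**

1. For a qcqs scheme $S$, exterior powers make $\Omega^\infty\mathrm{TC}(S)$ a (special) λ-ring object in the homotopy category of spaces, naturally in $S$. The cyclotomic trace is a map of λ-rings.
2. For a commutative ring $R$ and every $r\ge1$, the resulting Adams operation $\psi^r$ on $\Omega^\infty\mathrm{TC}(R)$ lifts the operation on $\mathrm{THH}(R)=R\otimes S^1$ induced by the degree $r$ map of the circle.

### Previous work

Blumberg–Gepner–Tabuada [BGT] corepresented K-theory in $\mathcal M$. Ramzi–Sosnilo–Winges [RSW] proved that $\mathcal M$ is a localization of $\mathrm{Cat}$ and that every spectrum is a K-theory spectrum.

The closest results to Theorem A concern particular mapping spectra. Ramzi [Ra], and independently Efimov, showed that the endomorphism spectrum of the functor THH is $\mathbb S[S^1]$. Efimov [Ef] corepresented TR and TC of connective rings in $\mathcal M$. Correspondingly, a variant of TC built from K-theory of curves is the initial pointed $\mathbb A^1$-acyclic localizing invariant [MN, §7]. Theorem A accounts for all objects and all mapping spectra of $\mathrm{CycSp}^+$, and its universal property holds among arbitrary functors. This last point is what makes non-additive operations accessible.

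Barwick–Glasman–Mathew–Nikolaus proved the analogue of Theorem C for K-theory, and stated the expectation that it holds for TR [BGMN, §5]. Adams operations $\psi^r$ on $p$-typical TC with $p\nmid r$ were constructed in [ABGHLM]. For $p$-complete commutative rings, one can also transport operations from K-theory to $p$-adic TC by descent, using [CMM].

Filtrations on TC, and their comparison with K-theory, have been obtained by other methods; see [BMS, EM]. We make no claim identifying those filtrations with γ-filtrations. To my knowledge, Theorems A, C and D and Corollary B are new.

### Idea of the proof

By the Dundas–McCarthy theorem, THH is pro-corepresented on motives by free algebras on a generator of very negative degree. This way of using the theorem comes from [Ra]. We show that the THH of these same algebras pro-corepresents the forgetful functor on $\mathrm{CycSp}^+$. Together, these two facts force the counit to be an equivalence.

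The filtration used in the second step is modelled on the Lindenstrauss–McCarthy tower [LM] and on the corepresentability of TR [BM2, McC]. The formal part of the proof of Theorem C follows [BGMN].

## 2. Conventions and cited results

We write $\mathbb T$ for the circle group, $\operatorname{Map}$ for mapping spaces and $\operatorname{map}$ for mapping spectra. Group actions are Borel. Localizations and functor categories of large ∞-categories are formed in a larger universe.

**(R1) Cyclotomic spectra** [NS]. A cyclotomic spectrum is a spectrum $X$ with a $\mathbb T$-action and equivariant maps $\varphi_p:X\to X^{tC_p}$ for all primes $p$. The ∞-category $\mathrm{CycSp}$ is stable and presentable, and the forgetful functor to spectra is conservative and preserves colimits. The spectrum $\operatorname{map}_{\mathrm{CycSp}}(Y,X)$ is the equalizer of
$$\alpha,\beta:\operatorname{map}(Y,X)^{h\mathbb T}\rightrightarrows\prod_p\operatorname{map}(Y,X^{tC_p})^{h\mathbb T},$$
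where $\alpha(f)=(\varphi_p f)_p$ and $\beta(f)=(f^{tC_p}\varphi_p)_p$ [NS, II.1.5, II.1.7]. We put $\mathrm{TC}(X)=\operatorname{map}_{\mathrm{CycSp}}(\mathbb S,X)$.

For a bounded below spectrum $Z$ with the appropriate action, the following hold.

- (a) For a finite group $\Gamma$, we have $Z^{t\Gamma}\simeq\lim_j(\tau_{\le j}Z)^{t\Gamma}$. The spectrum $Z^{tC_p}$ is $p$-complete [NS, I.2.6, I.2.9].
- (b) The map $Z^{t\mathbb T}\to(Z^{tC_p})^{h\mathbb T}$ is a $p$-completion [NS, II.4.2].
- (c) The Tate diagonal $Z\to(Z^{\otimes p})^{tC_p}$ is a $p$-completion. This is the Segal conjecture [NS, III.1.7].

**(R2) Motives** [BGT]. Let $U_a:\mathrm{Cat}\to\mathcal M_a$ and $U:\mathrm{Cat}\to\mathcal M$ be the universal additive and localizing invariants preserving filtered colimits. Their targets are stable and presentable, and $\mathcal M_a\to\mathcal M$ is a Bousfield localization.

If $B\in \mathrm{Cat}$ is compact, then $U_aB$ is compact and $\operatorname{map}(U_aB,U_aC)$ is the connective K-theory of $\operatorname{Fun}^{\rm ex}(B,C)$. With $\mathbf 1=U(\mathrm{Sp}^\omega)$, the spectrum $\operatorname{map}(\mathbf 1,UC)$ is the nonconnective K-theory $K(C)$.

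The functor $\mathrm{THH}:\mathrm{Cat}\to\mathrm{CycSp}$ is a symmetric monoidal localizing invariant preserving filtered colimits [BM1, BGT, HN]. It therefore induces left adjoints $H_a:\mathcal M_a\to\mathrm{CycSp}$ and $H:\mathcal M\to\mathrm{CycSp}$. The cyclotomic trace is the effect of $H$ on $\operatorname{map}(\mathbf 1,-)$.

**(R3) Motives as a localization** [RSW, Theorem 1.5 and §2]. The functor $U$ is the Dwyer–Kan localization of $\mathrm{Cat}$ at the functors that it inverts. With these as weak equivalences and the fully faithful functors as cofibrations, $\mathrm{Cat}$ is an ∞-category of cofibrant objects.

**(R4) Fractions** ([Ci, 7.2.8, 7.2.16]; see [RSW, §2]). In an ∞-category of cofibrant objects, the mapping space from $B$ to $C$ in the localization is $\operatorname{colim}\operatorname{Map}(B,C')$. The colimit runs over the full subcategory of objects under $C$ spanned by the trivial cofibrations $C\to C'$.

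**(R5) The Dundas–McCarthy theorem** ([DM], [HNS, Theorem 4.42], in the form given in [Ra, §1]). For a finite spectrum $V$, let $A(V)=\bigoplus_{m\ge0}V^{\otimes m}$ be the free $\mathbb E_1$-ring, and put
$$N(V)=\operatorname{cofib}\big(U_a\mathrm{Sp}^\omega\to U_a\operatorname{Perf}A(V)\big).$$
Since $N(0)=0$, the objects $N_n=\Sigma^nN(S^{-n})$ form a tower $\cdots\to N_2\to N_1$. There is an equivalence of functors $\mathcal M_a\to\mathrm{Sp}$
$$\theta:\operatorname{colim}_n\operatorname{map}(N_n,-)\xrightarrow{\ \sim\ }H_a.$$
Indeed, $\operatorname{Fun}^{\rm ex}(\operatorname{Perf}A(S^{-n}),C)$ is the category of pairs $(c,\ c\to\Sigma^nc)$. So on $U_aC$ this is the identification of stable K-theory with THH, and both sides preserve colimits.

**(R6) THH of a free algebra** [AMMN, Appendix A], [Ma, §3]. Word length gives a $\mathbb T$-equivariant decomposition, natural in $V$,
$$H_aN(V)=\bigoplus_{m\ge1}Y_m(V),\qquad Y_m(V)\simeq\mathbb T_+\wedge_{C_m}V^{\otimes m}.$$
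The Frobenius is assembled from maps $\varphi_p:Y_m(V)\to Y_{pm}(V)^{tC_p}$.

## 3. Maps out of THH of a free algebra

Let $\bar\rho_m$ be the reduced real regular representation of $C_m$, which has dimension $m-1$. For $n\ge1$ put
$$Y^n=H_aN_n=\bigoplus_{m\ge1}Y^n_m,\qquad Y^n_m\simeq\mathbb T_+\wedge_{C_m}S^{-n\bar\rho_m}.$$
The underlying spectrum of $Y^n_m$ has two cells, in dimensions $-n(m-1)$ and $1-n(m-1)$. We have $Y^n_1=\mathbb S[\mathbb T]$. Let $e_n\in\pi_0Y^n_1=\mathbb Z$ be the generator.

**Lemma 3.1.** Let $X$ be a bounded below spectrum with $\mathbb T$-action. For every prime $p$ and every $k\geq 1$, both of the equivariant maps
$$\operatorname{map}(Y^n_{pk},X)^{tC_p}\longrightarrow\operatorname{map}\big((Y^n_{pk})^{tC_p},X^{tC_p}\big)\xrightarrow{\ \varphi_p^*\ }\operatorname{map}(Y^n_k,X^{tC_p})$$
are equivalences.

*Proof.* The first map comes from the lax monoidal structure of $(-)^{tC_p}$. It is defined with any $C_p$-spectrum $Y$ in place of $Y^n_{pk}$. For $Y=\mathbb S[C_p]$, both sides vanish. For $Y=\mathbb S$ it is an equivalence, because $\mathbb S\to\mathbb S^{tC_p}$ is a $p$-completion and $X^{tC_p}$ is $p$-complete.

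The first map is therefore an equivalence on the thick subcategory generated by these two objects. This subcategory is closed under duals. It contains $Y^n_{pk}$, whose dual is a shift of the suspension spectrum of the finite $C_p$-complex $\mathbb T_+\wedge_{C_{pk}}S^{n\bar\rho_{pk}}$.

For the second map, it suffices to show that $\varphi_p:Y_k(V)\to Y_{pk}(V)^{tC_p}$ is a $p$-adic equivalence for finite $V$. Let $B_q=A(V)^{\otimes(q+1)}$ be the cyclic bar construction. Its weight $k$ part $B_q(k)$ is a finite spectrum. Let $B'_\bullet$ be the weight $pk$ part of the $p$-fold edgewise subdivision, so that $B'_q$ is the weight $pk$ part of $B_q^{\otimes p}$. By construction [NS, §III.2], $\varphi_p$ is the composite
$$|B_\bullet(k)|\longrightarrow|(B'_\bullet)^{tC_p}|\longrightarrow|B'_\bullet|^{tC_p}.$$

In degree $q$, the first arrow is the Tate diagonal of $B_q(k)$, followed by the inclusion of the summand $B_q(k)^{\otimes p}\subset B'_q$. The remaining summands are permuted freely by $C_p$, so their Tate construction vanishes. By (R1c), the first arrow is a $p$-adic equivalence.

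The $p(q+1)$ tensor factors of $B'_q$ form $q+1$ orbits under $C_p$. If $q>pk$, then in each summand some orbit other than the zeroth consists entirely of factors of weight zero. Such a summand is degenerate. Hence $B'_\bullet$ is $pk$-skeletal, and the exact functor $(-)^{tC_p}$ commutes with its realization. So the second arrow is an equivalence. ∎

**Proposition 3.2.** Let $X$ be a cyclotomic spectrum whose underlying spectrum is $c$-connective. Then evaluation at $e_n$,
$$\operatorname{map}_{\mathrm{CycSp}}(Y^n,X)\longrightarrow X,$$
has $(c+n)$-connective fibre.

*Proof.* Put $Z_m=\operatorname{map}(Y^n_m,X)$. By (R1) and Lemma 3.1, the source is the fibre of
$$\beta-\alpha:\prod_{m\ge1}Z_m^{h\mathbb T}\longrightarrow\prod_{m\ge1}\ \prod_{p\mid m}(Z_m^{tC_p})^{h\mathbb T}.$$
Here the factor $\operatorname{map}(Y^n_k,X^{tC_p})^{h\mathbb T}$ has been given the index $(m,p)=(pk,p)$. The $(m,p)$-component of $\beta$ is the canonical map $Z_m^{h\mathbb T}\to(Z_m^{tC_p})^{h\mathbb T}$. The $(m,p)$-component of $\alpha$ depends only on the factor with index $m/p$.

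So $\beta-\alpha$ induces a map between the products over $m\le M$. Call its fibre $F_M$. Then the source is $\lim_MF_M$, and the projection to $F_1=Z_1^{h\mathbb T}\simeq X$ is evaluation at $e_n$. For $m\ge2$,
$$\operatorname{fib}(F_m\to F_{m-1})\simeq\operatorname{fib}\Big(Z_m^{h\mathbb T}\to\prod_{p\mid m}(Z_m^{tC_p})^{h\mathbb T}\Big).\tag{1}$$
By (R1b), the product in (1) is the $m$-adic completion of $Z_m^{t\mathbb T}$.

Now $Z_m$ is coinduced from the $C_m$-spectrum $X_m=S^{n\bar\rho_m}\otimes X$. Thus $Z_m^{h\mathbb T}\to Z_m^{t\mathbb T}$ is identified with $X_m^{hC_m}\to X_m^{tC_m}$. By (R1a), the target is a limit of spectra, each killed by a power of $m$. It is therefore already $m$-adically complete.

It follows that (1) is $(X_m)_{hC_m}$, which is $(c+n(m-1))$-connective. These connectivities are at least $c+n$ and tend to infinity with $m$. The proposition follows. ∎

## 4. Proofs of Theorem A and Corollary B

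Let $\theta_n:\operatorname{map}(N_n,-)\to H_a$ be the components of the equivalence in (R5).

**Lemma 4.1.** Up to sign, $\theta_n$ is the natural transformation $f\mapsto H_a(f)(e_n)$.

*Proof.* By the Yoneda lemma, $\theta_n$ is $f\mapsto H_a(f)(u_n)$ for some $u_n\in\pi_0Y^n$. The transition maps send $u_{n+1}$ to $u_n$. They preserve weights, because the decomposition (R6) is natural.

Let $m\ge2$. The top cell of $Y_m^{n+2}$ has dimension $1-(n+2)(m-1)$, which is less than the dimension $-n(m-1)$ of the bottom cell of $Y_m^n$. So $Y_m^{n+2}\to Y_m^n$ is null on underlying spectra. Hence $u_n\in\pi_0Y_1^n$.

The functor $V\mapsto Y_1(V)$ is exact, so the transition maps in weight one are equivalences. Therefore $u_n=\pm a\,e_n$ for an integer $a$ independent of $n$.

Finally, evaluate $\theta$ on $U_a\mathrm{Sp}^\omega$. The element $1\in\pi_0\mathbb S$ equals $H_a(f)(u_n)$ for some $n$ and $f$. So it is divisible by $a$, and $a=\pm1$. ∎

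### Proof of Theorem A(2)

Let $G_a$ be right adjoint to $H_a$, with counit $\varepsilon$. Let $X$ be a cyclotomic spectrum whose underlying spectrum is $c$-connective. By Lemma 4.1, the composite
$$\operatorname{map}_{\mathrm{CycSp}}(Y^n,X)\simeq\operatorname{map}(N_n,G_aX)\xrightarrow{\ \theta_n\ }H_aG_aX\xrightarrow{\ \varepsilon\ }X$$
is evaluation at $\pm e_n$. By Proposition 3.2 its fibre is $(c+n)$-connective. Passing to the colimit over $n$ shows that $\varepsilon\theta$ is an equivalence. Since $\theta$ is an equivalence, so is $\varepsilon$.

The right adjoint of $\mathcal M_a\to\mathcal M$ is fully faithful, so $\varepsilon$ is identified with the counit $HGX\to X$. ∎

### Proof of Theorem A(1)

Let $L:\mathcal M\to\mathcal L$ be the Bousfield localization at the maps inverted by $H$ [HTT, 5.5.4.15–16]. Every object $GX$ is local.

Suppose $HM$ is bounded below. By Theorem A(2) and the triangle identity, $H$ inverts the unit $M\to GHM$. So this unit is the localization of $M$, and for every motive $M'$,
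$$\operatorname{map}_{\mathcal L}(LM',LM)\simeq\operatorname{map}_{\mathcal M}(M',GHM)\simeq\operatorname{map}_{\mathrm{CycSp}}(HM',HM).\tag{2}$$
Let $\mathcal L^+\subset\mathcal L$ consist of the objects whose image under $H$ is bounded below. The functor $\mathcal L^+\to\mathrm{CycSp}^+$ is fully faithful by (2), and essentially surjective by Theorem A(2).

By (R3) and (R4), every object of $\mathcal M$ is the motive of a category. Every morphism has the form $U(s)^{-1}U(f)$ for exact functors $s$ and $f$, and $H$ inverts it exactly when $f\in W$. Hence $LU$ identifies $\mathcal L$ with $\mathrm{Cat}[W^{-1}]$, and $\mathcal L^+$ is the essential image of $\mathrm{Cat}^+$.

It remains to show that $\mathrm{Cat}^+[W^{-1}]\to\mathrm{Cat}[W^{-1}]$ is fully faithful. Both $\mathrm{Cat}$ and $\mathrm{Cat}^+$ are ∞-categories of cofibrant objects, with weak equivalences $W$ and the fully faithful functors as cofibrations. To see this, note that (R3) supplies the factorizations. Moreover, a pushout of a fully faithful functor is fully faithful and has the same quotient, so THH carries such a pushout to a pushout. This gives the axiom on pushouts of weak equivalences, and shows that $\mathrm{Cat}^+$ is closed under pushouts along cofibrations.

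For $C\in\mathrm{Cat}^+$, the trivial cofibrations out of $C$ are the same in both categories. So (R4) gives the same mapping spaces in both localizations. ∎

### Proof of Corollary B

(1) This is the universal property of the localization.

(2) Given $X$, choose $C$ with $\mathrm{THH}(C)\simeq\Sigma^{-1}X$. Let $P\in\operatorname{Ind}C$ be the sum of countably many copies of each object of $C$. Let $D$ be the thick subcategory generated by $P$; it contains $C$.

The exact functor $x\mapsto\bigoplus_{\mathbb N}x$ preserves $D$, so $\mathrm{THH}(D)=0$ by the Eilenberg swindle. Hence $\mathrm{THH}(D/C)\simeq X$. The idempotent-completed quotient $D/C$ is generated by one object, so it is $\operatorname{Perf}A$ for an $\mathbb E_1$-ring $A$.

(3) Let $F$ be a functor from $\mathrm{Cat}$ or $\mathrm{Cat}^+$ to spaces or spectra. Write $F\to F^W$ for the initial map to a functor inverting $W$; it is given by left Kan extension along the localization. Taking colimits over the trivial cofibrations $C\to C'$ gives
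$$\operatorname{colim}F(C')\longrightarrow\operatorname{colim}F^W(C')\simeq F^W(C).$$
This map is an equivalence. Indeed, both sides preserve colimits in $F$, and for corepresentable functors and their shifted suspension spectra the claim is (R4). In particular, $(-)^W$ commutes with restriction to $\mathrm{Cat}^+$.

Since $U$ is a localization, the left Kan extension of $K$ along $U$ is $\operatorname{map}(\mathbf 1,-)$. Its further extension along $L$ is $\operatorname{map}_{\mathcal L}(L\mathbf 1,-)$. By (2), the map $K\to K^W$ is the trace $K\to\mathrm{TC}$ on $\mathrm{Cat}^+$. The same argument applies to $\Omega^\infty K$, and to the corepresentable functor $\iota=\operatorname{Map}(\mathrm{Sp}^\omega,-)$.

(4) By (R3) and (R4), the unit $UC\to GHUC$ is equivalent to $U(f)$ for a fully faithful functor $f:C\to C'$. Then $f\in W$ and $UC'$ is local. By (2), $K(C')\to\mathrm{TC}(C')$ is an equivalence. ∎

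**Proposition 4.2.** There is a cyclotomic spectrum, necessarily unbounded below, that is not the THH of any stable ∞-category.

*Proof.* Let $E_p=\Sigma^{-p^2}\mathbb F_p$ with trivial action, and choose a nonzero class $y_p\in\pi_0E_p^{tC_p}=\mathbb F_p$. Put $X=\mathbb S[\mathbb T]\oplus\bigoplus_pE_p$, and let $x$ be the generator of $\mathbb S[\mathbb T]$. Define $\varphi_p$ by $x\mapsto y_p$ on the first summand and by zero on the rest.

Suppose $X\simeq\mathrm{THH}(C)$. By (R5) and Lemma 4.1, $x=f(e_n)$ for some $n$ and some cyclotomic map $f:Y^n\to X$. Take a prime $p\ge n$. The component $f':Y_p^n\to E_p$ is equivariantly null, since its source is $(-n(p-1))$-connective and $-n(p-1)>-p^2$. But compatibility with Frobenius gives $y_p=(f')^{tC_p}\varphi_p(e_n)=0$, a contradiction. ∎

## 5. Polynomial functors

For $C\in\mathrm{Cat}$, let $\gamma:C\to\Gamma_dC$ be the universal $d$-excisive functor to an object of $\mathrm{Cat}$ [BGMN]. Restriction along $\gamma$ identifies exact functors $\Gamma_dC\to D$ with $d$-excisive functors $C\to D$. This also holds for $D=\mathrm{Sp}$, since a functor from a small category lands in a small thick subcategory.

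We compute $\mathrm{THH}(\Gamma_dC)$ using the formula $\mathrm{THH}(E)=\int^{e\in E}\operatorname{map}(e,e)$ [HNS].

For functors $F:I^{\rm op}\to\mathrm{Sp}$ and $F':I\to\mathrm{Sp}$ and a spectrum $Q$, the end formula for natural transformations [Gl, §2] gives
$$\operatorname{map}\Big(\int^iF(i)\otimes F'(i),\,Q\Big)\simeq\operatorname{nat}\big(F',\operatorname{map}(F(-),Q)\big).\tag{3}$$
This implies the co-Yoneda formulas
$$\int^iF(i)\otimes\Sigma^\infty_+\operatorname{Map}(a,i)\simeq F(a),\qquad \int^iF(i)\otimes\operatorname{map}(a,i)\simeq F(a).\tag{4}$$
In the second formula, $I$ is stable and $F$ is exact.

**Lemma 5.1.** Let $E\in\mathrm{Cat}$, and let $g:I\to E$ be a functor for which restriction $\operatorname{Fun}^{\rm ex}(E,\mathrm{Sp})\to\operatorname{Fun}(I,\mathrm{Sp})$ is fully faithful. Then for every biexact $B:E^{\rm op}\times E\to\mathrm{Sp}$, the map $\int^iB(gi,gi)\to\int^eB(e,e)$ is an equivalence.

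*Proof.* Both sides preserve colimits in $B$. Biexact functors are generated under colimits by those of the form $F(x)\otimes F'(y)$ with $F$ and $F'$ exact. For these the claim follows from (3), since $F'$ and $\operatorname{map}(F(-),Q)$ are exact. ∎

**Proposition 5.2.** The spectrum $\mathrm{THH}(\Gamma_dC)$ has a finite filtration with layers $\Theta_k(C)_{h\Sigma_k}$ for $0\le k\le d$, where
$$\Theta_k(C)\simeq\bigoplus_{\sigma\in\Sigma_k}\mathrm{THH}(C)^{\otimes\,\#\{\text{cycles of }\sigma\}}.$$
The filtration and this equivalence of spectra are natural in $C$. In particular, $\Gamma_d$ preserves $W$ and $\mathrm{Cat}^+$.

*Proof.* By Lemma 5.1, $\mathrm{THH}(\Gamma_dC)\simeq\int^{c\in C}\operatorname{map}(\gamma c,\gamma c)$.

For fixed $a$, the map
$$\Sigma^\infty_+\operatorname{Map}(a,-)\to\operatorname{map}(\gamma a,\gamma(-))$$
is the $d$-excisive approximation, because its target corepresents evaluation at $a$ on $d$-excisive functors. Goodwillie's construction $P_d$ commutes with precomposition by exact functors [HA, §6.1.1]. Applying this to $\operatorname{map}(a,-)$ gives
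$$\operatorname{map}(\gamma a,\gamma b)\simeq P_d(\Sigma^\infty_+\Omega^\infty)\big(\operatorname{map}(a,b)\big),$$
naturally in $a$, $b$ and $C$. The layers of the Goodwillie tower of $\Sigma^\infty_+\Omega^\infty$ are $Z\mapsto(Z^{\otimes k})_{h\Sigma_k}$ [Ku, §6]. We obtain the filtration, with
$$\Theta_k(C)=\int^c\operatorname{map}(c,c)^{\otimes k}.$$

The constant functor $\mathbb S$ is $\Sigma^\infty_+\operatorname{Map}(0,-)$, so $\Theta_0(C)=\mathbb S$ by (4). For $k\ge1$, consider
$$\int^{c,\,c_1,\dots,c_k}\ \bigotimes_i\operatorname{map}(c_i,c)\ \otimes\ \Sigma^\infty_+\prod_i\operatorname{Map}(c,c_i).$$
Integrating out the $c_i$ gives $\Theta_k(C)$. On the other hand, $\prod_i\operatorname{Map}(c,c_i)=\operatorname{Map}(c,\bigoplus_jc_j)$. Integrating out $c$ instead therefore gives
$$\Theta_k(C)\simeq\bigoplus_{f:\{1,\dots,k\}\to\{1,\dots,k\}}\ \int^{c_1,\dots,c_k}\bigotimes_i\operatorname{map}(c_i,c_{f(i)}).$$

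If $j$ is not in the image of $f$, then $c_j$ occurs only contravariantly. By (4), the coend over $c_j$ is evaluation at $c_j=0$, and the summand vanishes.

If $f$ is a permutation, use the composition equivalence $\int^b\operatorname{map}(a,b)\otimes\operatorname{map}(b,c)\simeq\operatorname{map}(a,c)$ from (4). It contracts each cycle of $f$ to one copy of $\mathrm{THH}(C)$. All these maps are natural in exact functors. ∎

### Proof of Theorem C

Let $j:\mathrm{Cat}^+\to\mathcal P$ be the inclusion. For a space-valued functor $F$ on $\mathcal P$, again write $F\to F^W$ for the initial map to a functor inverting $W$. We claim that
$$j^*(F^W)\simeq(j^*F)^W.\tag{5}$$

The left side inverts $W$. So we must show that $j^*F\to j^*(F^W)$ is a local equivalence, meaning a map inverted by $(-)^W$.

By [HTT, 5.5.4.15], the map $F\to F^W$ lies in the strongly saturated class generated by the maps
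$$\operatorname{Map}_{\mathcal P}(C',-)\to\operatorname{Map}_{\mathcal P}(C,-),\qquad (C\to C')\in W.$$
Since $j^*$ preserves colimits, it is enough to consider these generators. The restriction of such a generator is
$$\operatorname{colim}_d\operatorname{Map}(\Gamma_dC',-)\longrightarrow\operatorname{colim}_d\operatorname{Map}(\Gamma_dC,-).$$
By Proposition 5.2, this is a colimit of local equivalences of functors on $\mathrm{Cat}^+$. This proves (5).

Define $\mathrm{tc}=\iota^W$ on $\mathcal P$. By (5) and Corollary B(3), the map $\iota\to\mathrm{tc}$ extends $\iota\to\Omega^\infty\mathrm{TC}$. The functor $\mathrm{tc}$ preserves finite products, because these agree in $\mathcal P$ and in $\mathrm{Cat}^+$.

Any other extension inverts $W$, so the space of maps to it from $\mathrm{tc}$ under $\iota$ is contractible. Such a map becomes an equivalence after applying $j^*$, and $j^*$ is conservative. This proves uniqueness.

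By [BGMN, Theorem 1.1], $\Omega^\infty K$ extends to a functor on $\mathcal P$ under $\iota$. By (5) and Corollary B(3), the map $\iota^W\to(\Omega^\infty K)^W$ is an equivalence. The composite $\Omega^\infty K\to(\Omega^\infty K)^W\simeq\mathrm{tc}$ extends the trace.

Finally, consider the functor $E(C)=\iota\operatorname{Fun}(B\mathbb N,C)$ on $\mathcal P$. Its restriction $j^*E$ is corepresented by $\operatorname{Perf}\mathbb S[t]$. By (5) and Theorem A, the forgetful map $E^W\to\mathrm{tc}$ restricts to
$$\operatorname{Map}_{\mathrm{CycSp}}\big(\mathrm{THH}(\mathbb S[t]),\mathrm{THH}(C)\big)\to\operatorname{Map}_{\mathrm{CycSp}}\big(\mathbb S,\mathrm{THH}(C)\big).$$
The fibre over zero is $\Omega^\infty\mathrm{TR}(C)$, because the reduced THH of $\mathbb S[t]$ corepresents TR on $\mathrm{CycSp}^+$ [McC]. The base point $0\in\iota C$ is natural for functors preserving zero objects, and hence so is this fibre. ∎

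## 6. The λ-ring structure

**Lemma 6.1.**

1. A cofibre sequence $F'\to F\to F''$ of polynomial functors gives $\mathrm{tc}(F)\simeq\mathrm{tc}(F')+\mathrm{tc}(F'')$.
2. The polynomial functor $C\times D\to C\otimes D$ induces the usual product $\mathrm{tc}(C)\times\mathrm{tc}(D)\to\mathrm{tc}(C\otimes D)$.

*Proof.* (1) For large $d$, the sequence is obtained by precomposing a cofibre sequence of exact functors on $\Gamma_dC$ with $\gamma$. Now use additivity of TC.

(2) Both maps are natural in $(C,D)\in\mathrm{Cat}^+\times\mathrm{Cat}^+$. By Theorem A and the Yoneda lemma, such a transformation is determined by its value on $(1,1)$ when $C=D=\mathrm{Sp}^\omega$. Both values are $1$. ∎

### Proof of Theorem D(1)

Let $\mathrm{Pol}_k$ be the exact category of strict polynomial functors over $\mathbb Z$ in $k$ variables, of bounded degree and with finitely generated free values.

An object of $\mathrm{Pol}_k$ acts on finite projective modules over every commutative ring $R$. It extends uniquely to a polynomial functor $\operatorname{Perf}(R)^k\to\operatorname{Perf}(R)$ [BGMN, §2.3]. This extension respects base change, tensor products and composition, and takes short exact sequences to cofibre sequences. Passing to the limit over affine opens gives polynomial functors $\operatorname{Perf}(S)^k\to\operatorname{Perf}(S)$. Also $\operatorname{Perf}(S)\in\mathrm{Cat}^+$, by Zariski descent for THH.

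By Lemma 6.1 we obtain ring homomorphisms
$$K_0(\mathrm{Pol}_k)\longrightarrow[\mathrm{tc}(S)^k,\mathrm{tc}(S)],$$
under which composition of functors goes to composition of maps. Put $\lambda^r=\mathrm{tc}(\Lambda^r)$.

Clearly $\lambda^0=1$, $\lambda^1=\mathrm{id}$, and $\lambda^r(1)=0$ for $r\ge2$. The formula for $\lambda^r(x+y)$ follows from the decomposition of $\Lambda^r(V\oplus V')$.

By Harris–Köck–Taelman [HKT], $K_0(\mathrm{Pol}_1)$ is the polynomial ring on the classes $[\Lambda^r]$, $r\geq 1$. Thus the character identifies it with the ring of symmetric functions. This gives the universal formula for $\lambda^r\lambda^s$.

The Cauchy filtration of $\Lambda^r(V\otimes V')$ [ABW, §III.2] shows that its class lies in the image of $K_0(\mathrm{Pol}_1)^{\otimes2}$. Classes in this image are determined by their characters. This gives the universal formula for $\lambda^r(xy)$.

These are all the axioms. The operations on K-theory are induced by the same functors, so the trace preserves them by Theorem C. ∎

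### Proof of Theorem D(2)

Write $\pi:\mathrm{tc}\to\Omega^\infty\mathrm{THH}$ for the canonical map. For $C\in\mathrm{Cat}^+$ put
$$h=\pi\circ\mathrm{tc}(\gamma):\mathrm{tc}(C)\to\Omega^\infty\mathrm{THH}(\Gamma_rC).$$

An $r$-excisive functor $F:C\to C$ with an endomorphism $\phi$ has a trace class
$$[F,\phi]\in\pi_0\mathrm{THH}\big(\operatorname{Fun}^{\rm ex}(\Gamma_rC,C)\big).$$
This class is linear in $\phi$ and additive in cofibre sequences of pairs $(F,\phi)$. Through the evaluation pairing it defines a map $[F,\phi]_*:\mathrm{THH}(\Gamma_rC)\to\mathrm{THH}(C)$, given on coends by $f\mapsto\phi\circ F(f)$.

Let $\sigma$ be an $r$-cycle. For $C=\operatorname{Perf}R$, we compute $[\otimes^r,\sigma]_*\circ h$ in two ways.

*First computation.* The Cauchy filtration of $\operatorname{Sym}^r(V\otimes\mathbb Z^r)$ has quotients $L_\mu V\otimes L_\mu\mathbb Z^r$ [ABW, §III.1]. Here $\mu$ runs over the partitions of $r$, and $L_\mu$ is the Schur functor whose character is the Schur function $s_\mu$.

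Take the part of weight $(1,\dots,1)$ in the variable $\mathbb Z^r$. This gives a $\Sigma_r$-equivariant filtration of $V^{\otimes r}$ with quotients $L_\mu V\otimes M_\mu$, where $M_\mu$ is a lattice with irreducible character $\chi_\mu$. Hence
$$[\otimes^r,\sigma]=\sum_\mu\chi_\mu(\sigma)\,[L_\mu,\mathrm{id}].$$
By Frobenius's character formula, $\sum_\mu\chi_\mu(\sigma)s_\mu$ is the $r$-th power sum. This is the symmetric function that defines $\psi^r$. Therefore
$$[\otimes^r,\sigma]_*\circ h\simeq\pi\circ\psi^r.\tag{6}$$

*Second computation.* For any $C\in\mathrm{Cat}^+$, let $\sigma$ act on $C^{\otimes r}$ by cyclic permutation. Lemma 5.1 and formula (4) give natural equivalences
$$\mathrm{THH}(C^{\otimes r};\sigma):=\int^z\operatorname{map}(z,\sigma z)\simeq\int^{c_1,\dots,c_r}\bigotimes_{i\in\mathbb Z/r}\operatorname{map}(c_i,c_{i+1})\simeq\mathrm{THH}(C).\tag{7}$$

The functor $c\mapsto c\otimes\cdots\otimes c$ induces an exact functor $\delta:\Gamma_rC\to C^{\otimes r}$ with an equivalence $\delta\simeq\sigma\delta$. This gives a natural map $\delta_*:\mathrm{THH}(\Gamma_rC)\to\mathrm{THH}(C^{\otimes r};\sigma)$.

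Under (7), the natural transformation $\delta_*h$ sends the class of the object $\mathbb S\in\mathrm{Sp}^\omega$ to the class of its identity map, which is $1$. So does $\pi$. By Theorem A and the Yoneda lemma, $\delta_*h\simeq\pi$.

Now take $C=\operatorname{Perf}R$. The tensor product $m:C^{\otimes r}\to C$ is $\sigma$-invariant. It therefore induces a map $m_*:\mathrm{THH}(C^{\otimes r};\sigma)\to\mathrm{THH}(C)$, and $m_*\delta_*=[\otimes^r,\sigma]_*$.

By Morita invariance, $\mathrm{THH}(C^{\otimes r};\sigma)$ is the cyclic bar construction of $R^{\otimes r}$ with coefficients twisted by $\sigma$. This is $R\otimes\mathrm{sd}_rS^1$, where $\mathrm{sd}_rS^1$ is a circle with $r$ edges. The equivalence (7) is induced by collapsing all but one edge, a map of degree one. The map $m_*$ is induced by the $r$-fold covering $\mathrm{sd}_rS^1\to S^1$. This is McCarthy's description of the Adams operation; see [ABGHLM].

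Writing $[r]$ for the degree $r$ map of the circle, we conclude that
$$[\otimes^r,\sigma]_*\circ h\simeq(R\otimes[r])\circ\pi.$$
Comparison with (6) gives $\pi\circ\psi^r\simeq(R\otimes[r])\circ\pi$. ∎
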